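\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Non-homogenization of forced mean curvature flow]{Mean Curvature Flow with Coercive Random Forcing: Non-Homogenization in $d\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that forced mean curvature flow need not homogenize in stationary ergodic media in dimensions $d\geq3$, even when the forcing is smooth, positive, and satisfies the Lions--Souganidis condition with an arbitrarily large constant. In our example the arrival times are uniformly Lipschitz, but almost surely, in an open set of directions, initially flat fronts have no asymptotic speed. Thus finite range of dependence cannot be weakened to ergodicity in the theorem of Armstrong and Cardaliaguet \cite{AC}. The proof rests on a new estimate, which says that a front remembers the instant at which two of its pieces collided. It also gives periodic media with a non-convex effective Hamiltonian.
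\end{abstract}
\maketitle

\section{Introduction}
Let a region $S_t\subset\R^d$ expand with outward normal velocity
\begin{equation}\label{e.front}
V_n=-\kappa+c(x),
\end{equation}
where $\kappa$ is the sum of the principal curvatures, positive for balls, and $c>0$ is a stationary ergodic random field. Start from $S_0=\{x\cdot e\leq0\}$ and let $m(x)$ be the time at which the front reaches $x$. The basic question is whether there is an asymptotic speed, that is, whether $m(te)/t$ converges to a constant $1/\bar c(e)$. Closely related is the question of homogenization: whether the solutions of the rescaled level set equation
\begin{equation}\label{e.levelset}
u^\ep_t=\ep\tr\left[(I-\tfrac{Du^\ep\otimes Du^\ep}{|Du^\ep|^2})D^2u^\ep\right]+c(\tfrac x\ep)|Du^\ep|\ \hbox{ in }\ \R^d\times(0,\infty)
\end{equation}
converge to solutions of $\bar u_t=\bar H(-D\bar u)$, where $\bar H(p)=\bar c(p/|p|)|p|$.

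The standard structural hypothesis is the Lions--Souganidis condition
\begin{equation}\label{e.LS}
\inf_{\R^d}\,\big(c^2-(d-1)|Dc|\big)>0,
\end{equation}
which makes $m$ Lipschitz. Under \eqref{e.LS} homogenization holds if $c$ is periodic or almost periodic (Lions and Souganidis \cite{LS}), if it has a finite range of dependence (Armstrong and Cardaliaguet \cite{AC}), or if its law is rotation invariant (Cardaliaguet and Souganidis \cite{CS}). Feldman \cite{Feldman} showed, for finite range media in the plane, that $\inf c>0$ suffices, because it gives a Lipschitz estimate at large scales. The counterexample of Caffarelli and Monneau \cite{CM} in $d\geq3$ violates \eqref{e.LS}, and there the Lipschitz estimate itself fails.

These results leave the question of whether \eqref{e.LS} gives homogenization in every stationary ergodic medium. One might well expect so. The Hamiltonian $c(x)|p|$ is convex, without the curvature term the answer is yes \cite{RT,Souganidis}, and the curvature is a small correction when $|Dc|\ll c^2$. We show that the answer is no, and that no larger constant in place of $d-1$ helps.

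\begin{theorem}\label{t.main}
Let $d\geq3$ and $\lambda>0$. There is an $\R^d$-stationary and ergodic random field $c$, smooth, with deterministic bounds on $c$ and on each of its derivatives, such that
\begin{equation}\label{e.adm}
c\geq1\ \hbox{ and }\ \lambda|Dc|\leq c^2\ \hbox{ in }\R^d,
\end{equation}
and such that the following holds for some constants $0<c_-<c_+$ and some nonempty open set $\mathcal E\subset S^{d-1}$. Almost surely, for every $e\in\mathcal E$, the arrival time from $\{x\cdot e\leq0\}$ satisfies
\[\liminf_{t\to\infty}\frac{m(te)}t\leq\frac1{c_+}<\frac1{c_-}\leq\limsup_{t\to\infty}\frac{m(te)}t,\]
and the solution of \eqref{e.levelset} with $u^\ep(x,0)=-x\cdot e$ satisfies
\[\liminf_{\ep\to0}u^\ep(0,1)\leq c_-<c_+\leq\limsup_{\ep\to0}u^\ep(0,1).\]
Neither quantity converges in probability to a constant.
\end{theorem}

The cause is deterministic. For $V_n=c(x)$ Huygens' principle holds: the evolution of a union is the union of the evolutions, and $\bar H$ is convex. Curvature can destroy this property, even on the homogenized scale.

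\begin{theorem}\label{t.periodic}
Let $d\geq3$ and $\lambda>d-1$. There is a smooth periodic $c$ satisfying \eqref{e.adm} whose effective Hamiltonian $\bar H$ is not convex.
\end{theorem}

The proof has two parts. The first, in Section \ref{s.collision}, is the main new point. We start two interlaced rows of disks in the plane at times $-s$ and $s$. They merge into a flat front at height $t-g(s)$. An optimal control formula would make $g$ concave, and we show that $g$ need not be. When two fronts touch, the total curvature jumps, and so does the growth rate of the enclosed area. Consequently a delay of the collision by $\tau$ delays the entire front, forever, by a fixed fraction of $\tau$. A tiny dent in one front, at the point of contact, therefore has an effect proportional to its depth and not to its area. By placing weak inclusions near the contact point at many scales we raise $g''$, somewhere, by a fixed amount per scale, while $Dc$ stays small.

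The second part, in Sections \ref{s.network} and \ref{s.random}, turns this configuration into a gate with two inputs and one output. We connect infinitely many gates by thin sets on which $c$ is large, which is possible when $d\geq3$. The arrival time is then controlled by a non-convex discrete Hamilton--Jacobi equation, and we give the gates random delays following Ziliotto \cite{Ziliotto}.

\subsection{Literature}
Convex Hamilton--Jacobi equations homogenize in stationary ergodic media, both without viscosity \cite{RT,Souganidis} and with a linear viscous term \cite{KRV,LS2}. Ziliotto \cite{Ziliotto} found the first counterexample for a non-convex Hamiltonian. Feldman and Souganidis \cite{FS} extended it to Hamiltonians with a strict saddle, and Feldman, Fermanian and Ziliotto \cite{FFZ} to viscous equations. Recently Jin \cite{Jin} showed that viscosity can destroy homogenization for quasiconvex Hamiltonians. Our random plates in Section \ref{s.random} are taken from \cite{Ziliotto,FS}. In all of these works the Hamiltonian is non-convex to begin with, whereas in \eqref{e.front} the only freedom is the scalar $c$.

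For \eqref{e.front} in a general ergodic medium, \cite{CS} proves convergence in certain directions, so one cannot expect failure in all of them. Outside the range of \eqref{e.LS}, Gao and Kim \cite{GK} constructed head and tail speeds in periodic media. Fischer and Ingmanns \cite{FI1,FI2} obtained quantitative homogenization in isotropic finite range media with sparse obstacles, for almost every driving force. The idea of shaping an effective Hamiltonian by disjoint fast channels in $d\geq3$ goes back to Hedlund \cite{Hedlund}.

\subsection{Related open problems}
Our media have large contrast $\sup c/\inf c$, and the second derivatives of $c$ are large near the collision points. We do not know whether homogenization can fail when $c$ is close to $1$ in $C^1$. We suspect that it cannot when $c$ is close to $1$ in $C^2$. Our media also have long range dependence, so they do not decide the case of rapidly decaying correlations, which is raised in \cite{AC}. The construction says nothing about $d=2$.

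\section{Set Up and Preliminary Results}

\subsection{Viscosity solutions}
Equations are meant in the viscosity sense \cite{CIL}, with the semicontinuous envelopes of the operator where the gradient vanishes. For bounded Lipschitz $c$, the level set flow $S\mapsto S_t$ of closed sets is a semigroup, monotone in $S$ and in $c$. It agrees with the classical flow while the latter is smooth, and it contains every smooth family of sets which starts inside $S$ and has $V_n\leq-\kappa+c$. See \cite{BSS,GGIS}.

The words subsolution and supersolution will refer to the equation
\begin{equation}\label{e.arrival}
-\tr\left[(I-\tfrac{Dm\otimes Dm}{|Dm|^2})D^2m\right]+c(x)|Dm|=1.
\end{equation}
We use the following standard rules without comment. If $u$ is a subsolution, then so are $u+a$, $u\wedge a$ and $\theta u$, for $a\in\R$ and $0\leq\theta\leq1$. (For $u\wedge a$ this uses that the operator is geometric.) The maximum of two subsolutions is a subsolution, and a subsolution remains one when $c$ is decreased. Both notions are stable under locally uniform convergence of the function and of $c$.

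\subsection{The class of media}
Fix $d\geq3$. Increasing $\lambda$ only strengthens the theorems, so we assume $\lambda\geq6d$. A forcing is \emph{admissible} if it is bounded, Lipschitz, and satisfies \eqref{e.adm}. The second condition in \eqref{e.adm} says that $1/c$ is $\lambda^{-1}$-Lipschitz.

\subsection{Notations}
We write $\wedge$ and $\vee$ for minimum and maximum, and $|z|_\infty$ for the maximum norm. The letter $C$ denotes a large constant which can vary between occurrences. Its permitted dependence is specified in each construction.

\section{Properties of the Arrival Time}
The results of this section hold in $\R^d$ and in $\R^2$. Let $c$ be admissible. The initial set $S$ is either a closed half-space or, in $\R^2$, a union of closed disks of radius at least $R_0$ at mutual distance at least $2$. Here $R_0\geq2$ is a sufficiently large numerical constant. By \cite[Theorem 3.3]{Feldman}, see also \cite[Appendix A]{AC}, we have $S_t=\{m\leq t\}$, where the arrival time $m\geq0$ solves \eqref{e.arrival} outside $S$. Moreover each truncation $m\wedge A$ is Lipschitz, and in Hausdorff distance
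\begin{equation}\label{e.haus}
d_H(S_t,S_s)\leq C(d)|t-s|^{1/2}+2\|c\|_\infty|t-s|.
\end{equation}
Comparison with planes or circles gives $m\leq2\dist(\cdot,S)$. Note that $m$ is a subsolution in the whole space, since a test function touching it from above at a point of $S$ has a minimum there.

The next two lemmas are variants of known ones \cite{AC,LS}. We give the proofs because we need statements which do not involve $\sup c$.

\begin{lemma}\label{l.comp}
Let $O$ be open and let $c\geq1$ be bounded and Lipschitz on $O$. Let $u$ and $v$ be Lipschitz on $\bar O$, and respectively a subsolution and a supersolution in $O$.
\begin{enumerate}[label=(\roman*)]
\item If $0<\theta<1$ and $\sup_O(\theta u-v)<\infty$, then $\partial O\neq\emptyset$ and $\sup_O(\theta u-v)=\sup_{\partial O}(\theta u-v)$.
\item If $v$ is bounded below and $u\leq v$ on $\partial O$, then $u\leq v$ in $O$.
\end{enumerate}
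\end{lemma}

\begin{proof}
Suppose (i) fails. For small $\ep$, and then all small $\eta$, the function
\[\theta u(x)-v(y)-\tfrac1{4\ep}|x-y|^4-\eta(1+|x|^2)^{1/2}\]
attains its maximum in $O\times O$, and there $|x-y|^3\leq C\ep$. By \cite[Theorem 3.2]{CIL} the viscosity inequalities for $\theta u$ and $v$, with right sides $\theta$ and $1$, hold with matrices satisfying
\[X\leq Y+C\eta I,\qquad|X|+|Y|\leq C(\ep^{-1}|x-y|^2+\eta).\]
Let $\eta\to0$ along a subsequence on which $x-y\to\xi$ and $X,Y,c(x),c(y)$ converge. Both gradients tend to $\ep^{-1}|\xi|^2\xi$. If $\xi=0$, the supersolution inequality becomes $0\geq1$. Otherwise we subtract the inequalities and get $1-\theta\leq C\ep^{-1}|\xi|^4\leq C\ep^{1/3}$, which is false for small $\ep$.

For (ii), add a constant to both functions so that $v\geq0$, apply (i) to $u\wedge A$, and let $\theta\to1$ and $A\to\infty$.
\end{proof}

\begin{lemma}\label{l.lip}
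The arrival time $m$ is $2$-Lipschitz.
\end{lemma}

\begin{proof}
Let $u=m\wedge A$ and $0<\theta<1$, and suppose that $\theta u(x)-u(y)-2|x-y|$ has a positive supremum. Along a maximizing sequence $|x-y|$ is bounded and $u(y)\leq\theta A$. Both points stay away from $S$, because $u\leq2\dist(\cdot,S)$. Translating and passing to limits of $u$ and $c$, we may assume that the supremum is attained at a pair with $r=|x-y|>0$, with $u$ a subsolution near $x$ and a supersolution near $y$.

Put $k=2c-1\geq c$, so that $1/k$ is $2\lambda^{-1}$-Lipschitz. Let $\tr'$ be the trace over $(x-y)^\perp$. By \cite[Theorem 3.2]{CIL} there are matrices with
\[\tr'X>k(x),\qquad\tr'Y\leq k(y),\qquad X\xi\cdot\xi-Y\xi'\cdot\xi'\leq\tfrac3r|\xi-\xi'|^2\ \hbox{ for all }\xi,\xi'.\]
Taking $\xi=\xi'$ shows that $a=1/k(x)$ is larger than $b=1/k(y)$. Now take $\xi=a\tau$ and $\xi'=b\tau$, and sum over $\tau$ in an orthonormal basis of $(x-y)^\perp$:
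\[a-b\leq a^2\tr'X-b^2\tr'Y\leq\tfrac{3(d-1)}r(a-b)^2\leq\tfrac{6(d-1)}\lambda(a-b).\]
This contradicts $\lambda\geq6d$. Finally let $\theta\to1$ and $A\to\infty$.
\end{proof}

\section{Colliding Fronts in $2$-d}\label{s.collision}
In this section points of $\R^2$ are written $(x,y)$. Fix an integer $L\geq10(\lambda+R_0)$ and let
\[P_1=(-L+4L\Z)\times\{0\},\qquad P_2=(L+4L\Z)\times\{0\}.\]
We call a function \emph{symmetric} if it is invariant under the reflections in the lines $y=0$ and $x=\pm L$. Let $R(t)$ be the radius of a circle evolving with $c=1$, so that $R'=1-1/R$, normalized by $R(0)=L/2$. For $|s|\leq1$ let $S^s$ be the union of the disks of radius $R(s)$ centered on $P_1$ and those of radius $R(-s)$ centered on $P_2$. Let $m^s_f$ be the arrival time from $S^s$ in the medium $c=1+f$.

\begin{theorem}\label{t.gate}
There are $\delta\in(0,\frac14)$ and a smooth symmetric $f$, supported in $(2L\Z\times\{0\})+(-2,2)^2$, with $0\leq f\leq1$ and $|Df|\leq\frac1{2\lambda}$, such that the limit
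\[g_f(s)=\lim_{|y|\to\infty}\big(m^s_f(x,y)-|y|\big)\]
exists uniformly in $x\in\R$ and $s\in I=(-\delta,\delta)$, is $1$-Lipschitz on $I$, and is not concave.
\end{theorem}

\subsection{A family of media}
Fix $f_0\in C_c^\infty((-2,2)^2)$ with $0\leq f_0\leq2$, even in $y$, nonincreasing in $|y|$, and equal to $2-y^2$ on $[-1,1]^2$. Fix $b\in C_c^\infty((-\frac1{4L},\frac1{4L})\times(1,2))$ with $0\leq b\leq1$, $|Db|\leq1$ and $b(0,\frac32)>0$. For $|x_0|\leq\frac12$ and $\rho\in\{\frac12,\frac14,\frac18,\dots\}$ define the \emph{inclusion}
\[b_{x_0,\rho}(x,y)=\rho^2\,b\left(\frac{x-x_0}{\rho^2},\frac{|y|}\rho\right).\]
Let $\F$ be the set of symmetric functions which are given on $|x|\leq L$ by
\[f=\delta\Big(f_0-\sum_{j=1}^Jb_{x_j,\rho_j}\Big),\qquad J\geq0,\quad\rho_1,\dots,\rho_J\hbox{ distinct}.\]
The inclusions in this sum have disjoint supports. On the support of $b_{x_0,\rho}$ we have $|Db_{x_0,\rho}|\leq1$ and $|\partial_yb_{x_0,\rho}|\leq\rho\leq|y|$. So, however large $J$ is,
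\begin{equation}\label{e.class}
0\leq f\leq2\delta,\qquad|Df|\leq C\delta,\qquad f_y\leq0\ \hbox{ for }y\geq0.
\end{equation}
We take $\delta$ small enough that $|Df|\leq\frac1{2\lambda}$. Throughout this section, constants and the error terms $o_\delta(1)$, which vanish as $\delta\to0$, are \emph{uniform in $f\in\F$ and $s\in I$}. Until $\delta$ is fixed, after Lemma \ref{l.graph}, the constants are also independent of $\delta$.

\subsection{The flow before and after the collision}
Let $\Omega_i(t)$ be the evolution, in the medium $1+f$, of the single disk with center $((-1)^iL,0)$ which has radius $R(t)$ for $|t|\leq1$. Define $T_*$ by $R(T_*)=L$. In polar coordinates $\partial\Omega_i(t)$ solves a quasilinear parabolic equation. As long as the radial function is close to $R(t)$ in $C^{5/2,5/4}$, the term containing $f$ is $O(\delta)$ in $C^{1/2,1/4}$, by \eqref{e.class}. Schauder estimates and continuation show that $\partial\Omega_i(t)$ is a smooth polar graph up to time $T_*+1$, within $o_\delta(1)$ of $R(t)$ together with two space derivatives and one time derivative.

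Thus, for $|t-T_*|\leq1$, these curves have curvature in $[\frac1{2L},\frac2L]$ and speed in $[\frac12,2]$, and each quadrant of $\Omega_i(t)$ gains area at the rate $\frac\pi2(R(t)-1)+o_\delta(1)$.

Let $(\xi_i(t),0)$ be the point of $\partial\Omega_i(t)$ on the axis near the origin. The \emph{collision time} $T=T_f(s)$ and \emph{collision point} $x_f(s)$ are defined by
\[\xi_1(T+s)=\xi_2(T-s)=x_f(s).\]
We have $T=T_*+o_\delta(1)$ and $x_f(s)=o_\delta(1)$. Differentiating in $s$ shows that $x_f'$ is the harmonic mean of the two speeds, so
\begin{equation}\label{e.move}
\tfrac12\leq x_f'(s)\leq2.
\end{equation}
For $t\leq T$ the set $S^s_t$ is the union of $\Omega_1(t+s)$, $\Omega_2(t-s)$ and their translates by the period. By the lower bound on the curvature,
\begin{equation}\label{e.cusp}
S^s_T\cap\{|x|\leq L\}\subset\{|x-x_f(s)|\geq\tfrac1{4L}y^2\}.
\end{equation}
After the collision the front consists of two graphs. The proof of the next lemma uses standard methods and is in Appendix \ref{a.graph}.

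\begin{lemma}\label{l.graph}
For $t\geq T$ we have $S^s_t=\{|y|\leq Y(x,t)\}$. The function $Y$ is continuous and even about $x=\pm L$. For $t>T$ it is a smooth solution of
\begin{equation}\label{e.graph}
Y_t=(\arctan Y_x)_x+c(x,Y)\sqrt{1+Y_x^2},
\end{equation}
and:
\begin{enumerate}[label=(\roman*)]
\item $Y\geq t-T$ and $Y_t\geq\frac12\sqrt{1+Y_x^2}$;
\item $|Y_x|\leq C(1+(t-T)^{-1})$;
\item $Y(x,t)-Y(x,T)\leq C(t-T)^{1/4}$ for $t\leq T+1$;
\item there is a number $g_f(s)$ with $|t-Y(x,t)-g_f(s)|\leq Ce^{-t/C}$.
\end{enumerate}
\end{lemma}

Part (iv) gives the limit in Theorem \ref{t.gate} for every $f\in\F$. It is $1$-Lipschitz in $s$, because $S^{s'}\subset S^s_{|s-s'|}$.

We now fix $\delta$. Below, all integrals in $x$ are over $[-L,L]$. As $\delta\to0$, $Y(\cdot,T)$ converges uniformly to the function whose graph is two quarter circles of radius $L$, of total length $\pi L$. Length is lower semicontinuous under uniform convergence. So by (iii) there is $t_*\in(0,\frac12)$ such that, for all small $\delta$,
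\begin{equation}\label{e.after}
\frac d{dt}\int Y\,dx=\int c(x,Y)\sqrt{1+Y_x^2}\,dx\geq\pi L-1\quad\hbox{for }T<t\leq T+2t_*.
\end{equation}
Decreasing $t_*$, we may assume $e^{5t_*}(\pi L-3)\leq\pi L-2$. Since $\pi>3$, we can fix $\delta$ so small that, in addition, $|x_f(s)|\leq\frac12$ and all the collision times lie in an interval of length $t_*$ on which
\begin{equation}\label{e.before}
\frac d{dt}\,\frac{|\Omega_1(t+s)|+|\Omega_2(t-s)|}4\leq\pi L-3.
\end{equation}
The gap between \eqref{e.after} and \eqref{e.before} comes from the jump of the total curvature.

\subsection{The front remembers the collision time}
We first need a stability estimate which holds up to the singular time. It uses only an upper bound for the curvature, and this is automatic for an expanding front.

\begin{lemma}\label{l.area}
Let $Y^1$ and $Y^2$ be as in Lemma \ref{l.graph}, for media $c^1,c^2\in1+\F$, each translated in time so that its collision time is $0$. Then for $t\geq0$
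\[\int(Y^1-Y^2)_+(x,t)\,dx\leq e^{5t}\left[\int(Y^1-Y^2)_+(x,0)\,dx+2\int\!\!\int_0^\infty(c^1-c^2)_+\,dy\,dx\right].\]
\end{lemma}

\begin{proof}
The left side is continuous, and locally Lipschitz for $t>0$. For almost every $t$ its derivative is the sum of $\int_J(Y^1-Y^2)_t\,dx$ over the components $J$ of $\{Y^1>Y^2\}\cap[-L,L]$. The ordering of the slopes at the endpoints of $J$ gives $\int_J(\arctan Y^1_x-\arctan Y^2_x)_x\,dx\leq0$.

Let $\nu(x)$ be the upward unit normal of the graph of $Y^1$, and consider the vector field $c^2(x,y)\nu(x)$. Its divergence is $c^2\kappa+Dc^2\cdot\nu\leq5$, because the curvature of that graph is $\kappa=c^1-V_n\leq2$. It has no flux through $x=\pm L$. The divergence theorem between the two graphs gives
\[\int_Jc^2(x,Y^1)\sqrt{1+(Y^1_x)^2}\,dx-\int_Jc^2(x,Y^2)\sqrt{1+(Y^2_x)^2}\,dx\leq5\int_J(Y^1-Y^2)\,dx.\]
Hence, by \eqref{e.graph} and Lemma \ref{l.graph}(i),
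\[\frac d{dt}\int(Y^1-Y^2)_+\,dx\leq5\int(Y^1-Y^2)_+\,dx+2\int(c^1-c^2)_+(x,Y^1)\,Y^1_t\,dx.\]
Apply Gr\"onwall's inequality and change variables from $t$ to $y=Y^1(x,t)$.
\end{proof}

Now let $f\in\F$, and suppose that $\tilde f=f-\delta b_{x_0,\rho}$, extended symmetrically, is also in $\F$, with $4\rho\leq t_*$. We mark the objects associated with $\tilde f$ by a tilde. By comparison $\tilde\Omega_i\subset\Omega_i$, and for each $s$ we have $\tilde T\geq T$, $\tilde Y\leq Y$ and $g_{\tilde f}(s)\geq g_f(s)$.

\begin{lemma}\label{l.harnack}
For $s\in I$ the difference $W=Y-\tilde Y$ satisfies
\[C^{-1}\int W(x,\tilde T+t_*)\,dx\leq g_{\tilde f}(s)-g_f(s)\leq C\int W(x,\tilde T+3)\,dx.\]
\end{lemma}

\begin{proof}
For $t\geq\tilde T+t_*/2$ both graphs lie above the new inclusion and have bounded slope, by Lemma \ref{l.graph}. So $W\geq0$ is a periodic solution of a uniformly parabolic equation $W_t=(a_2W_x)_x+a_1W_x+a_0W$ with bounded coefficients. The parabolic Harnack inequality \cite[Chapter VI]{Lieberman} gives
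\[\sup W(\cdot,\tilde T+t_*)\leq C\inf W(\cdot,\tilde T+2),\qquad\sup W(\cdot,\tilde T+2)\leq C\inf W(\cdot,\tilde T+3).\]
After time $\tilde T+2$ both graphs lie in the region where $c=\tilde c=1$, so $a_0=0$. By the maximum principle the limit of $W$, which is $g_{\tilde f}(s)-g_f(s)$, lies between the infimum and the supremum of $W(\cdot,\tilde T+2)$.
\end{proof}

\begin{proposition}\label{p.memory}
For every $s\in I$,
\[g_{\tilde f}(s)-g_f(s)\geq C^{-1}\big(T_{\tilde f}(s)-T_f(s)\big).\]
\end{proposition}

\begin{proof}
Let $\tau=\tilde T-T\in[0,t_*]$. We compare the two flows at equal times after their respective collisions. By $\tilde\Omega_i\subset\Omega_i$ and \eqref{e.before},
\[\int\big(\tilde Y(x,\tilde T)-Y(x,T)\big)_+\,dx\leq(\pi L-3)\tau.\]
Since $\tilde c\leq c$, Lemma \ref{l.area} and the choice of $t_*$ give
\[\int\big(\tilde Y(x,\tilde T+t_*)-Y(x,T+t_*)\big)\,dx\leq(\pi L-2)\tau.\]
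On the other hand, by \eqref{e.after},
\[\int\big(Y(x,\tilde T+t_*)-Y(x,T+t_*)\big)\,dx\geq(\pi L-1)\tau.\]
Subtracting, $\int W(x,\tilde T+t_*)\,dx\geq\tau$. Now use Lemma \ref{l.harnack}.
\end{proof}

\subsection{Failure of concavity}
We place an inclusion inside the cusp \eqref{e.cusp}, where it cannot affect the collision time. After a slight change of $s$, one front has to cross it just before the collision.

\begin{lemma}\label{l.step}
There is $\gamma>0$ with the following property. Let $f\in\F$, $s\in I$ and $x_0=x_f(s)$. For all sufficiently small dyadic $\rho$ the function $\tilde f=f-\delta b_{x_0,\rho}$ belongs to $\F$, and
\[(g_{\tilde f}-g_f)(s)\leq C\rho^5,\qquad(g_{\tilde f}-g_f)(s+4\rho^2)\geq\gamma\rho^4.\]
\end{lemma}

\begin{proof}
1. Only finitely many scales occur in $f$, so $\tilde f\in\F$ for small $\rho$. By \eqref{e.cusp} the support of $b_{x_0,\rho}$ is disjoint from $S^s_T$. So the two flows from $S^s$ coincide up to the collision. Since $\iint b_{x_0,\rho}\leq\rho^5$, the first bound follows from Lemmas \ref{l.area} and \ref{l.harnack}.

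2. Let $s'=s+4\rho^2\in I$ and $t'=T_f(s')+s'$. By \eqref{e.move}, $\xi_1(t')-x_0\in[2\rho^2,8\rho^2]$. For $|y|\leq1$ and $|t-T_*|\leq1$, write the right sides of $\partial\Omega_1(t)$ and $\partial\tilde\Omega_1(t)$ as $x=h(y,t)$ and $x=\tilde h(y,t)$. Both functions are even in $y$. Their time derivatives lie in $[\frac12,2]$ and their second $y$-derivatives are bounded by $2/L$. At $y_0=\frac32\rho$ we therefore have $h(y_0,t')-x_0\in[\rho^2,8\rho^2]$. So there is a time $t_0$ with
\[h(y_0,t_0)=x_0,\qquad\tfrac12\rho^2\leq t'-t_0\leq16\rho^2.\]
The difference $w=h-\tilde h\geq0$ solves
\[w_t-\frac{w_{yy}}{1+h_y^2}-a_1w_y-a_0w=\delta\,b_{x_0,\rho}(h,y)\sqrt{1+h_y^2}\geq0,\]
with $|a_0|+|a_1|\leq C$. Since $|h_y|\leq|y|$ and $b(0,\frac32)>0$, the right side is at least $\rho^2/C$ on a cylinder $\{|y-y_0|\leq\rho/C,\ |t-t_0|\leq\rho^2/C\}$.

Consider $\hat w(y,t)=\rho^{-4}w(\rho y,t'+\rho^2t)$. It is a nonnegative solution of a uniformly parabolic equation with bounded coefficients. The right side is nonnegative, and at least $1/C$ on a cylinder of size $1/C$ centered at a point of $\{\frac32\}\times[-16,-\frac12]$. A polynomial barrier gives $\hat w\geq1/C$ on a smaller cylinder. The weak Harnack inequality \cite[Chapter VII]{Lieberman} then gives $\hat w(0,0)\geq1/C$, that is,
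\[\tilde\xi_1(t')\leq\xi_1(t')-\rho^4/C.\]
Also $\tilde\xi_2\geq\xi_2$. So at time $T_f(s')$ the two perturbed fronts are still $\rho^4/C$ apart. They approach each other with speed at most $4$, so $T_{\tilde f}(s')-T_f(s')\geq\rho^4/C$. Proposition \ref{p.memory} gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.gate}]
Suppose that $g_f$ is concave on $I$ for every $f\in\F$. Let $\mu\in(-\infty,0]$ be the supremum of $g_f''(s)$ over all $f\in\F$ and all $s\in I$ at which $g_f$ has a second order Taylor expansion. For each $f$ these points have full measure, and the singular part of the measure $g_f''$ is nonpositive. Hence $g_f''\leq\mu$ as distributions, for every $f\in\F$.

Take such a pair $(f,s)$, let $\tilde f$ be as in Lemma \ref{l.step}, and put $\sigma=4\rho^2$. Using also $g_{\tilde f}(s-\sigma)\geq g_f(s-\sigma)$, we get as $\rho\to0$
\[\mu\geq\frac{g_{\tilde f}(s+\sigma)+g_{\tilde f}(s-\sigma)-2g_{\tilde f}(s)}{\sigma^2}\geq g_f''(s)-o(1)+\frac\gamma{16}-C\rho.\]
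Taking the supremum over $(f,s)$ gives $\mu\geq\mu+\gamma/16$, which is absurd.
\end{proof}

\section{A Network of Gates}\label{s.network}
From now on $f$ is fixed as in Theorem \ref{t.gate}, and $g=g_f$. Points of $\R^d$ are $x=(x_1,\dots,x_d)$, and planar objects are regarded as functions of $(x_1,x_2)$. Since $g$ is continuous and not concave, there are $s_0$ and $\sigma>0$, with $s_0\pm\sigma\in I$, such that
\[g(s_0\pm\sigma)-g(s_0)=\beta\pm\nu\sigma\quad\hbox{with }\beta>0.\]
As $g$ is $1$-Lipschitz, $\beta\leq\sigma<\frac14$ and $|\nu|\leq1$. For $|t_2-t_1|\leq2\sigma$ define
\[G(t_1,t_2)=\tfrac{t_1+t_2}2+g\big(s_0+\tfrac{t_2-t_1}2\big)-g(s_0).\]
Then $G$ commutes with the addition of constants, and
\begin{equation}\label{e.G}
G(t,t)=t,\qquad G(t_1,t_2)\geq t_1\wedge t_2,\qquad G(t\mp\sigma,t\pm\sigma)=t+\beta\pm\nu\sigma.
\end{equation}
We measure errors in units of $\alpha=\beta/10$. In this section constants may depend on all these data, but not on the scale $N$, the delays $\omega$, or the initial half-space.

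\subsection{The ideal gate}
Let $\Lambda(r)=1\vee(\lambda/r)$. Around a disk of radius $a$, with forcing $\Lambda$ of the distance to the disk, \eqref{e.arrival} has the radial solution
\[\phi_a(r)=\int_0^{r-a}\frac{d\varrho}{\Lambda(\varrho)-(a+\varrho)^{-1}}.\]
The integrand decreases in $a$ and is at least $1$ for $\varrho\geq\lambda$, so $\phi_1(L/2)-\phi_2(L/2)\geq1$. By continuity we can choose $a_1,a_2\in[1,2]$ with $\phi_{a_2}(L/2)-\phi_{a_1}(L/2)=2s_0$. The two \emph{inputs} are the arrays of solid cylinders
\[Z_i=\{x:\dist((x_1,x_2),P_i)\leq a_i\},\qquad i=1,2.\]

For $|t_2-t_1|\leq2\sigma$ define $U=U_{t_1,t_2}$ as follows. It equals $t_i$ on $Z_i$, and $t_i+\phi_{a_i}(r)$ where $r=\dist((x_1,x_2),P_i)\in[a_i,\frac L2+2]$. Elsewhere it equals
\[m_f^s+\tfrac12\sum_{i=1,2}\big(t_i+\phi_{a_i}(L/2)\big),\qquad s=s_0+\tfrac{t_2-t_1}2.\]
The two formulas agree for $\frac L2+1\leq r\leq\frac L2+2$. So $U$ is a $2$-Lipschitz solution of \eqref{e.arrival} outside $Z_1\cup Z_2$, with forcing $(1+f)\vee\Lambda(\dist(\cdot,Z_1\cup Z_2))$. By Theorem \ref{t.gate} there are constants $g_0$ and $H\geq10(\lambda+|g_0|)$, independent of $t_1,t_2$, such that
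\begin{equation}\label{e.flat}
\big|U-|x_2|-G(t_1,t_2)-g_0\big|\leq\alpha\quad\hbox{for }|x_2|\geq\tfrac H2-1.
\end{equation}
Given a \emph{delay} $\omega\in\{0,1\}$, the \emph{output} is $Z_3=\{x_2=H+\omega\}$, and the ideal gate is the medium
\[c_\omega=(1+f)\vee\Lambda\big(\dist(\cdot,Z_1\cup Z_2\cup Z_3)\big).\]
Put $K=H+g_0-\lambda/2\geq10$. The next lemma says that the output is reached at about the time $G(t_1,t_2)+K+\omega$.

\begin{lemma}\label{l.ideal}
\begin{enumerate}[label=(\roman*)]
\item Let $v$ be Lipschitz, and a subsolution in $\R^d$ for the forcing $c_\omega\wedge A$ for every $A\geq1$. If $v\leq0$ on $Z_1\cup Z_2$, then $v\leq K+\omega+\alpha$ on $Z_3$.
\item Suppose that
\begin{equation}\label{e.triple}
|t_2-t_1|\leq2\sigma\ \hbox{ and }\ t_1\vee t_2\leq t_3\leq G(t_1,t_2)+K+\omega-3\alpha.
\end{equation}
Then there is a $2$-Lipschitz $u:\R^d\to[t_1\wedge t_2,t_3]$, equal to $t_i$ within distance $\alpha/2$ of $Z_i$ for $i=1,2,3$, which is a subsolution for every continuous forcing $c\leq c_\omega$.
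\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply Lemma \ref{l.comp}(ii) to $v$ and $U_{0,0}+r\|Dv\|_\infty$ in $\{\dist(\cdot,Z_1\cup Z_2)>r\}$, and let $r\to0$. This gives $v\leq U_{0,0}$. By \eqref{e.flat} and a second comparison, in $\{x_2>H/2\}$ we have
\[v\leq g_0+\tfrac H2+\alpha+\int_{H/2}^{x_2}\frac{dy}{\Lambda(|H+\omega-y|)\wedge A}.\]
Take $x_2=H+\omega$ and let $A\to\infty$.

(ii) Write $G=G(t_1,t_2)$. Start with $U-\alpha$, and replace it by $(U-\alpha)\vee t_i$ where $\dist((x_1,x_2),P_i)\leq L/2$. This changes nothing near the boundary of those cylinders. Then take the minimum with $G+g_0+\frac H2+1\geq t_1\vee t_2$, and call the result $u_1$. It equals $t_i$ within distance $\alpha/2$ of $Z_i$ for $i=1,2$, and by \eqref{e.flat} it is constant for $|x_2|\geq\frac H2+2$. So $u_1$ is a subsolution for every $c\leq c_\omega$. Next let
\[\psi(x)=G+g_0-2\alpha+\int_0^{x_2\wedge(H+\omega)}\frac{dy}{\Lambda(H+\omega-y)}.\]
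This solves the equation with forcing $c_\omega$ for $\frac H2-1<x_2<H+\omega$. By \eqref{e.flat}, $\psi\leq u_1$ for $|x_2-\frac H2|\leq1$. Also $\psi\geq G+K+\omega-3\alpha\geq t_3$ for $x_2\geq H+\omega-\alpha$. So we can take $u=u_1\wedge t_3$ for $x_2\leq H/2$, and $u=(u_1\vee\psi)\wedge t_3$ for $x_2\geq H/2$.
\end{proof}

\subsection{Construction of the medium}
Write sites of $\Z^d$ as $z=(n,j,k)\in\Z\times\Z\times\Z^{d-2}$, and define the two \emph{parents} of $z$ by
\[z^1=(n-1,\,j-(-1)^n,\,k),\qquad z^2=(n-1,\,j+(-1)^n,\,k).\]
Both maps $z\mapsto z^i$ are bijections. Let $\omega:\Z^d\to\{0,1\}$. For each site we will build a connected set $Z(z)$, called a \emph{conductor}, and a gate with delay $\omega(z)$, inputs $Z(z^1),Z(z^2)$ and output $Z(z)$.

We first draw the network on a macroscopic scale. In the hyperplane $\{x_2=0\}$ take the three rectangles
\[\Sigma_1=\{-1\leq x_3\leq4\},\qquad\Sigma_2=\{-4\leq x_3\leq1\},\qquad\Sigma_3=\{-1\leq x_1\leq4\},\]
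where in each case the remaining coordinates range over $[-1,1]$. They contain, respectively, the points $q_1=4e_3$, $q_2=-4e_3$ and $q_3=4e_1$. For $z\in\Z^d$ and $i=1,2$, join $10z+q_i$ to $10z^i+q_3$ by a polygonal arc $\Gamma_i(z)$. We require that the family of arcs is $20\Z^d$-periodic, and that the arcs meet each other and the cubes $10w+[-4,4]^d$ only at endpoints. This concerns finitely many arcs in a torus, so it can be arranged by general position, as $d\geq3$.

Let $\Sigma(z)$ be the union of $10z+\Sigma_3$ with the sets $\Gamma_i(w)\cup(10w+\Sigma_i)$, for the two pairs $(w,i)$ such that $w^i=z$. Let $\Sigma'(z)$ be the part of $\Sigma(z)$ outside all the cubes $10w+(-2,2)^d$. The sets $\Sigma'(z)$ are at mutual distance at least $3r_0$, for some $r_0>0$.

Now let $N$ be a large multiple of $4L$. The conductor $Z(z)$ is obtained from $N\Sigma(z)$ by replacing each rectangle $10Nw+N\Sigma_i$ with $10Nw+Z_i^N$, where
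\begin{align*}
Z_i^N&=\{x\in Z_i:x-x_2e_2\in N\Sigma_i\}\cup\{Nq_i+te_1:|t|\leq N\},\qquad i=1,2,\\
Z_3^N&=\big(N\Sigma_3+(H+\omega(w))e_2\big)\cup\{Nq_3+te_2:0\leq t\leq H+\omega(w)\}.
\end{align*}
The added segments connect the cylinders and the output plate to the arcs. Any two points of $Z(z)$ are joined by a path in $Z(z)$ of length at most $CN$. Moreover $Z(z)$ lies within distance $H+1$ of $N\Sigma(z)$, and different conductors are at distance at least $1$. Let $Z$ be the union of the conductors. In the open cube $10Nw+(-4N,4N)^d$, the set $Z$ consists of parts of the inputs and output of the ideal gate centered at $10Nw$.

Fix a smooth $\chi:\R^d\to[0,1]$, equal to $1$ on $[-3,3]^d$ and compactly supported in $(-4,4)^d$. Put $\chi_w(x)=\chi(x/N-10w)$ and
\[F(x)=\sum_w\chi_w(x)f(x-10Nw),\qquad\ell(x)=\frac1{1+F(x)}\wedge\frac{N^{-2}+\dist(x,Z)}\lambda.\]
Our medium is
\begin{equation}\label{e.medium}
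c=1/(\ell*\varphi),
\end{equation}
where $\varphi$ is a standard mollifier supported in the ball of radius $N^{-2}$. For large $N$ the function $\ell$ is $\lambda^{-1}$-Lipschitz. So $c$ is admissible and smooth, $c\leq\lambda N^2$, and its derivatives are bounded independently of $\omega$. Shifting $\omega$ by $z\in2\Z^d$ translates $c$ by $10Nz$.

\subsection{Reduction to a discrete equation}
Let $m$ be the arrival time from a half-space $S$ in the medium \eqref{e.medium}, and put $m[z]=\max_{Z(z)}m$. By Lemma \ref{l.lip}, $|m[z]-m(10Nz)|\leq CN$. We claim that $m$ is almost constant on each conductor:
\begin{equation}\label{e.osc}
m[z]-C/N\leq m\leq m[z]\quad\hbox{on }Z(z).
\end{equation}
Indeed, if $x\in Z(z)$, the ball of radius $N^{-2}$ about $x$ is covered at time $m(x)+2N^{-2}$. Within distance $N^{-2}$ of $Z$ we have $c\geq\lambda N^2/3\geq dN^2$. So this ball remains covered when its center moves along $Z(z)$ with speed $N^2$, which proves \eqref{e.osc}.

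Call $\Theta:\Z^d\to\R$ a \emph{discrete subsolution} if $|\Theta(z)-\Theta(w)|\leq2K|z-w|_\infty$ for all $z,w$, and if for every $z$ the triple $(\Theta(z^1),\Theta(z^2),\Theta(z))$ satisfies \eqref{e.triple} with $\omega=\omega(z)$. Put $\theta=(K+6\alpha)/(K+7\alpha)$.

\begin{proposition}\label{p.network}
If $N$ is large enough, the following hold for every $\omega$ and every half-space $S$.
\begin{enumerate}[label=(\roman*)]
\item For every $z$, $\ m[z]\leq m[z^1]\vee m[z^2]+K+\omega(z)+2\alpha$.
\item If $\Theta$ is a discrete subsolution and $\Theta(z)\leq0$ whenever $10Nz\in S$, then $m(10Nz)\geq\theta\,\Theta(z)-CN$ for every $z$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Suppose that (i) fails along a sequence $N\to\infty$. We may assume that the delay $\omega(z)$ has the same value $\omega$ along the sequence. By \eqref{e.osc} and Lemma \ref{l.lip}, a subsequence of the functions $m(10Nz+\cdot)-m[z^1]\vee m[z^2]$ converges locally uniformly. Also $1/c(10Nz+\cdot)\to1/c_\omega$ locally uniformly. So the limit $v$ satisfies the hypotheses of Lemma \ref{l.ideal}(i). But $v\geq K+\omega+2\alpha$ on $Z_3$ by \eqref{e.osc}, a contradiction.

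2. For (ii) we build an approximate subsolution. By Lipschitz extension there is a $C$-Lipschitz function $a$ on $\R^d$ which equals $\Theta(z)$ within distance $r_0$ of $\Sigma'(z)$, for every $z$. Let $u_w$ be the function from Lemma \ref{l.ideal}(ii) for the triple $(\Theta(w^1),\Theta(w^2),\Theta(w))$, translated by $10Nw$. For $A>0$ define
\[\underline m=A\wedge\Big[\sum_w\chi_wu_w+\Big(1-\sum_w\chi_w\Big)a(\cdot/N)\Big].\]
Since $|u_w-a(\cdot/N)|\leq C$ on the support of $\chi_w$, the function $\underline m$ is $3$-Lipschitz for large $N$.

Moreover $\underline m=A\wedge\Theta(z)$ at every point $x$ within distance $\alpha/2$ of $Z(z)$. Indeed $u_w(x)=\Theta(z)$ if $\chi_w(x)>0$. And unless some $\chi_w(x)=1$, the point $x/N$ is within distance $r_0$ of $\Sigma'(z)$, so that $a(x/N)=\Theta(z)$.

Let $\Phi=\theta\underline m-m$, which is bounded above. By the hypothesis on $\Theta$ and the Lipschitz bound, there is a constant $C_0$ such that $\Phi\leq C_0N$ within distance $N$ of $S$, and also within distance $1$ of any conductor which comes within distance $1$ of $S$. It suffices to show that for large $N$, whatever $\omega,S,\Theta$ and $A$ are, $\sup\Phi\leq C_0N+1$. Suppose that this fails along a sequence $N\to\infty$.

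3. We claim that there is $\tau\in(0,1)$, independent of $N$, with
\begin{equation}\label{e.gap}
\Phi\leq\sup\Phi-\tau\quad\hbox{on }\{\dist(\cdot,Z)\leq\alpha/4\}.
\end{equation}
Let $E=\{\dist(\cdot,Z(z))\leq\alpha/2\}$. If $E$ meets $S$, the bound holds on $E$ by the choice of $C_0$. Otherwise take a smooth $\psi$, supported in $E$ and equal to $1$ within distance $\alpha/4$ of $Z(z)$, with $\|\psi\|_{C^2}\leq C$. On the support of $D\psi$ we have $c\leq C$. So for small $\tau$ the supersolution inequality prevents $m-\tau\psi$ from having an interior minimum in $E$. Hence $m\geq\min_{\partial E}m+\tau$ where $\psi=1$. Since $\underline m$ is constant on $E$, \eqref{e.gap} follows.

4. Choose $x_N$ with $\Phi(x_N)\geq\sup\Phi-1/N$. Then $\dist(x_N,S)\geq N$. Translate $x_N$ to the origin. Along a subsequence we have locally uniform limits
\[\underline m-\underline m(0)\to u,\qquad m-m(0)\to v,\qquad1\wedge\dist(\cdot,Z)\to\varrho,\qquad1/c\to\ell_\infty.\]
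On $O=\{\varrho>\alpha/4\}$ the forcing $1/\ell_\infty$ is bounded and Lipschitz, and $v$ is a supersolution for it.

We check that $u$ is a subsolution in $O$. The cutoffs and $a(\cdot/N)$ have gradients of order $1/N$. So either $u$ is constant, or $x_N$ stays at bounded distance from the support of some $\chi_w$. In the second case $u$ is obtained from a limit of $u_w-u_w(0)$ by multiplying by a number in $[0,1]$, truncating from above, and adding a constant. At bounded distance from the support of $\chi_w$, the forcing $(1/c+N^{-2})^{-1}$ is at most that of the ideal gate at $10Nw$, so $u_w$ is a subsolution for it. Passing to the limit, $u$ is a subsolution in $O$ for $1/\ell_\infty$.

Finally, $\theta u-v\leq0$ with equality at the origin, and $\theta u-v\leq-\tau$ outside $O$ by \eqref{e.gap}. This contradicts Lemma \ref{l.comp}(i).
\end{proof}

\section{Non-Convexity and Non-Homogenization}\label{s.random}
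Fix $N$ as in Proposition \ref{p.network}. Constants may now depend on $N$. Put
\[\mu=K+7\alpha=K+\beta-3\alpha,\qquad\nu_n=\tfrac12(-1)^n\nu,\qquad\Theta_\pm(n,j,k)=\mu n\pm\sigma(j+\nu_n).\]
The order of the parents alternates with $n$, and $\nu_n-\nu_{n-1}=(-1)^n\nu$. So \eqref{e.G} gives
\begin{equation}\label{e.planes}
\Theta_\pm(z)=G\big(\Theta_\pm(z^1),\Theta_\pm(z^2)\big)+K-3\alpha\quad\hbox{for all }z.
\end{equation}
In particular $\Theta_\pm$ are discrete subsolutions for every $\omega$.

\subsection{The periodic medium}
\begin{proof}[Proof of Theorem \ref{t.periodic}]
Take $\omega\equiv0$. Then $c$ is periodic, and $\bar H$ exists by \cite{LS}. Let $p_\pm=\frac\theta{10N}(\mu e_1\pm\sigma e_2)$. By Proposition \ref{p.network}(ii), applied to $\Theta_\pm-1$, the arrival time from $\{p_\pm\cdot x\leq0\}$ is at least $p_\pm\cdot x-C$. Hence $\bar H(p_\pm)\leq1$. For the half-space $\{x_1\leq0\}$, iterating Proposition \ref{p.network}(i) gives $m(10Nne_1)\leq(K+2\alpha)n+C$. So $\bar c(e_1)\geq10N/(K+2\alpha)$, and
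\[\bar H\Big(\frac{p_++p_-}2\Big)=\frac{K+6\alpha}{10N}\,\bar c(e_1)>1.\qedhere\]
\end{proof}

\subsection{Slow and fast plates}
We next show that the delays in a thin plate control the speed of the front, whatever the other delays are. Given $\eta\in(0,1)$, say that $\omega$ is \emph{slow at scale $M$} if
\[\omega=1\ \hbox{ on }\{|z|_\infty\leq2M,\ |z_2-j_0|\leq1\}\quad\hbox{for some integer }|j_0|\leq\eta M,\]
and \emph{fast at scale $M$} if
\[\omega=0\ \hbox{ on }\{|z|_\infty\leq2M,\ |z_3-k_0|\leq1\}\quad\hbox{for some integer }|k_0|\leq\eta M.\]

\begin{lemma}\label{l.plates}
There is $\eta\in(0,1)$ such that the following holds for all large $M\in4\Z$. Let $e\in S^{d-1}$ with $|e-e_1|<\eta$, let $\zeta\in[0,20N]^d$, $n_0\in\{0,-M/4\}$ and $n_1=n_0+M/4$. Let $\tau$ be the arrival time at $\zeta+10Nn_1e$ from $S=\zeta+\{x\cdot e\leq10Nn_0\}$.
\begin{enumerate}[label=(\roman*)]
\item If $\omega$ is fast at scale $M$, then $\tau<(K+3\alpha)M/4$.
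\item If $\omega$ is slow at scale $M$, then $\tau>(K+5\alpha)M/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $\eta$ or $M$.

(i) Let $k=(k_0,0,\dots,0)$. The points $10N(n_0,j,k)$ with $|j|\leq M/4$ are within distance $C\eta M+C$ of $S$, so $m[(n_0,j,k)]\leq C\eta M+C$. The site $(n_1,0,k)$ and its ancestors back to level $n_0$ all have $\omega=0$. Iterating Proposition \ref{p.network}(i), and then using Lemma \ref{l.lip}, we obtain
\[\tau\leq(K+2\alpha)M/4+C\eta M+C.\]

(ii) Define
\begin{align*}
\Theta_0(z)&=\mu n-\sigma|j-j_0+\nu_n|,\\
\Theta(z)&=\Theta_0(z)-(n+|k|_\infty-M)_++(-n-M)_+.
\end{align*}
We claim that $\Theta$ is a discrete subsolution. The Lipschitz bound and the first two inequalities in \eqref{e.triple} hold because $K\geq10$ and $\sigma<\frac14$. It remains to check the last inequality. If $|j-j_0|\geq2$, then $\Theta_0$ satisfies the identity \eqref{e.planes} at $z$. If $|j-j_0|\leq1$, then $G(\Theta_0(z^1),\Theta_0(z^2))\geq\mu(n-1)-3\sigma$ by \eqref{e.G}. Since $\beta+3\sigma\leq1$, this gives
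\[\Theta_0(z)\leq G\big(\Theta_0(z^1),\Theta_0(z^2)\big)+K-3\alpha+1.\]
The difference $\Theta-\Theta_0$ takes the same value at both parents of $z$, and its value at $z$ is no larger. It is smaller by at least $1$ unless $-M<n\leq M-|k|_\infty$. In that range $\omega(z)=1$ when $|j-j_0|\leq1$. This proves the claim.

If $10Nz\in S$, then $n\leq n_*:=n_0+C\eta(M+|j|+|k|_\infty)+C$. Apart from the bounded contribution of $\nu_n$, the formula for $\Theta$ is increasing in the real variable $n$, and $n_*\geq-M$. So at such sites
\[\Theta(z)\leq\mu n_*-\sigma|j-j_0|-(|k|_\infty-2M)_++1\leq\mu n_0+C\eta M+C,\]
provided that $\eta$ is small compared with $\sigma$. Also $\Theta(n_1,0,0)\geq\mu n_1-\eta M-1$. Proposition \ref{p.network}(ii), applied to $\Theta$ minus a constant, and Lemma \ref{l.lip} give
\[\tau\geq\theta\mu M/4-C\eta M-C=(K+6\alpha)M/4-C\eta M-C.\]
Both parts follow by taking $\eta$ small and then $M$ large.
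\end{proof}

\subsection{The random medium}
\begin{proof}[Proof of Theorem \ref{t.main}]
1. We define the delays by the method of \cite{Ziliotto}. Let $M_l=4^{l^2}$. Let $B_l(w)$, for $l\geq1$ and $w\in\Z^d$, be independent Bernoulli variables with $\P(B_l(w)=1)=M_l^{-d}$. Whenever $B_l(w)=1$ we lay down the plate of generation $l$
\[\{z:|z-w|_\infty\leq3M_l,\ |z_i-w_i|\leq1\},\]
where $i=2$ for even $l$ and $i=3$ for odd $l$. A given site lies in a plate of generation $l$ with probability at most $C/M_l$. So almost surely each site lies in finitely many plates. Put $\omega(z)=1$ if $z$ lies in some plate and the highest generation among these plates is even. Otherwise put $\omega(z)=0$.

Let $c$ be the medium \eqref{e.medium}, and let $\zeta$ be independent of the $B_l(w)$ and uniform in $[0,20N)^d$. The field $\omega$ is a factor of an i.i.d.\ field, so it is stationary and ergodic under $2\Z^d$. Therefore $c(\zeta+\cdot)$ is stationary and ergodic under $\R^d$. This is the field in the theorem. Its regularity and \eqref{e.adm} were checked after \eqref{e.medium}.

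2. Let $A_l$ be the event that $B_l(w)=1$ for some $|w|_\infty\leq\eta M_l$. These events are independent and $\inf_l\P(A_l)>0$. Let $A_l'$ be the event that a plate of generation higher than $l$ meets $\{|z|_\infty\leq2M_l\}$. Then
\[\P(A_l')\leq C\sum_{l'>l}M_l\,M_{l'}^{d-1}M_{l'}^{-d}\leq C4^{-2l}.\]
On $A_l\setminus A_l'$ the field $\omega$ is slow at scale $M_l$ if $l$ is even, and fast at scale $M_l$ if $l$ is odd. By the Borel--Cantelli lemmas, almost surely both cases occur infinitely often.

3. Put $\mathcal E=\{e\in S^{d-1}:|e-e_1|<\eta\}$, $t_l=10NM_l/4$, and
\[c_-=\frac{10N}{K+5\alpha},\qquad c_+=\frac{10N}{K+3\alpha}.\]
Let $e\in\mathcal E$, and work in the medium $c(\zeta+\cdot)$. Lemma \ref{l.plates} with $n_0=0$ gives $m(t_le)>t_l/c_-$ at large slow scales and $m(t_le)<t_l/c_+$ at large fast scales. This is the first assertion.

Next, $u^\ep(0,1)\geq\ep t$ exactly when the front from $\{x\cdot e\leq-t\}$ reaches the origin by time $1/\ep$. So Lemma \ref{l.plates} with $n_0=-M_l/4$ gives $u^\ep(0,1)<c_-$ for $\ep=c_-/t_l$ at large slow scales, and $u^\ep(0,1)\geq c_+$ for $\ep=c_+/t_l$ at large fast scales. This is the second assertion.

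Finally, $\P(A_l\setminus A_l')$ is bounded below for large $l$ of either parity. Hence neither $m(te)/t$ nor $u^\ep(0,1)$ converges in probability to a constant.
\end{proof}

\appendix
\section{Regularity after the collision}\label{a.graph}
The gradient bound below uses Kruzhkov's method of doubling the space variable, in the form developed by Andrews and Clutterbuck \cite{AnCl}.

\begin{proof}[Proof of Lemma \ref{l.graph}]
1. Translate time so that $T=0$, and write $S_t$ for the flow. We have $S_0=\{|y|\leq Y_0(x)\}$, where on $[-L,L]$ the function $Y_0$ is concave on each side of the collision point. By \eqref{e.cusp}, $|Y_0(x)-Y_0(x')|\leq2\sqrt{L|x-x'|}$. Take smooth initial data, even about $x=\pm L$, with the same H\"older bound and with values in $(Y_0,Y_0+\ep]$. Let $Y^\ep$ be the corresponding smooth solution of \eqref{e.graph}. Since $1\leq c\leq2$, we have $t<Y^\ep\leq C+2t$ while it exists. In particular $Y^\ep\leq C_1$ for $t\leq2$.

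2. Let $\Xi(y,t)=\eta e^{-2t}(y^3+3ty)$. We claim that for $t\leq2$
\begin{equation}\label{e.two}
\Xi\big(Y^\ep(x,t)-Y^\ep(x',t),t\big)-|x-x'|\leq0.
\end{equation}
Choose $\eta>0$, depending only on $L$, so small that \eqref{e.two} holds at $t=0$ and $\Xi_y\leq1$ on $[0,C_1]\times[0,2]$. Suppose that the left side has a positive maximum over some compact time interval starting at $0$. At the maximum point $t>0$, $x\neq x'$, and $y=Y^\ep(x,t)-Y^\ep(x',t)>0$. The first and second order conditions give
\[Y^\ep_x(x,t)=Y^\ep_x(x',t)=\pm\frac1{\Xi_y},\qquad\Xi_y\big(Y^\ep_{xx}(x,t)-Y^\ep_{xx}(x',t)\big)\leq-\frac{2\Xi_{yy}}{\Xi_y^2}.\]
Since $c$ is $1$-Lipschitz and nonincreasing in its second variable on $[0,\infty)$,
\[c(x,Y^\ep(x,t))-c(x',Y^\ep(x',t))\leq|x-x'|<\Xi.\]
So by \eqref{e.graph} the time derivative of the left side of \eqref{e.two} is at most
\[\Xi_t-\frac{2\Xi_{yy}}{1+\Xi_y^2}+\Xi\sqrt{1+\Xi_y^2}\leq\Xi_t-\Xi_{yy}+2\Xi=-3\eta e^{-2t}y<0.\]
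This contradiction proves \eqref{e.two}. Letting $x'\to x$ gives $|Y^\ep_x|\leq C/t$ for $t\leq2$. For $t\geq2$ the forcing equals $1$ on the graph, so $\sup|Y^\ep_x|$ is nonincreasing. Hence the equation is uniformly parabolic away from $t=0$, the solution is global, and its derivatives are locally bounded for $t>0$, uniformly in $\ep$.

3. By Lemma \ref{l.lip}, $S_0\subset\{|y|\leq Y^\ep(x,0)\}\subset S_{2\ep}$. By comparison,
\[S_t\subset\{|y|\leq Y^\ep(x,t)\}\subset S_{t+2\ep}.\]
Since $\bigcap_{\ep>0}S_{t+2\ep}=S_t$, the functions $Y^\ep$ converge for $t>0$ to a smooth solution $Y$ with $S_t=\{|y|\leq Y\}$. It satisfies (ii) and $Y\geq t$. Its normal velocity is at least $\frac12$ by Lemma \ref{l.lip}, which completes (i). Part (iii), and continuity at $t=0$, follow from \eqref{e.haus} and the H\"older bound for $Y_0$.

For $t\geq2$ the slope $P=Y_x$ is a periodic solution, with mean zero, of the uniformly parabolic equation
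\[P_t=\Big(\frac{P_x}{1+P^2}\Big)_x+\frac P{\sqrt{1+P^2}}P_x.\]
By the Harnack inequality its oscillation decays exponentially, so $|P|\leq Ce^{-t/C}$. The spatial mean of $Y-t$ has time derivative $O(\sup P^2)$, and (iv) follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AnCl} B. Andrews and J. Clutterbuck, \emph{Lipschitz bounds for solutions of quasilinear parabolic equations in one space variable}, J. Differential Equations 246 (2009).
\bibitem{AC} S. Armstrong and P. Cardaliaguet, \emph{Stochastic homogenization of quasilinear Hamilton--Jacobi equations and geometric motions}, J. Eur. Math. Soc. 20 (2018), 797--864.
\bibitem{BSS} G. Barles, H. M. Soner and P. E. Souganidis, \emph{Front propagation and phase field theory}, SIAM J. Control Optim. 31 (1993).
\bibitem{CM} L. A. Caffarelli and R. Monneau, \emph{Counter-example in three dimension and homogenization of geometric motions in two dimension}, Arch. Ration. Mech. Anal. 212 (2014).
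\bibitem{CS} P. Cardaliaguet and P. E. Souganidis, \emph{On the existence of correctors for the stochastic homogenization of viscous Hamilton--Jacobi equations}, C. R. Math. Acad. Sci. Paris 355 (2017).
\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{Feldman} W. M. Feldman, \emph{Mean curvature flow with positive random forcing in 2-d}, arXiv:1911.00488.
\bibitem{FFZ} W. M. Feldman, J.-B. Fermanian and B. Ziliotto, \emph{An example of failure of stochastic homogenization for viscous Hamilton--Jacobi equations without convexity}, arXiv:1905.07295.
\bibitem{FS} W. M. Feldman and P. E. Souganidis, \emph{Homogenization and non-homogenization of certain non-convex Hamilton--Jacobi equations}, J. Math. Pures Appl. 108 (2017).
\bibitem{FI1} J. Fischer and J. Ingmanns, \emph{Quantitative homogenization of forced geometric motions through random fields of obstacles}, arXiv:2603.12179.
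\bibitem{FI2} J. Fischer and J. Ingmanns, \emph{A sufficient criterion for ballistic behavior of forced geometric motions in random environment}, arXiv:2611.32724.
\bibitem{GK} H. Gao and I. Kim, \emph{Head and tail speeds of mean curvature flow with forcing}, arXiv:1809.09343.
\bibitem{GGIS} Y. Giga, S. Goto, H. Ishii and M.-H. Sato, \emph{Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains}, Indiana Univ. Math. J. 40 (1991).
\bibitem{Hedlund} G. A. Hedlund, \emph{Geodesics on a two-dimensional Riemannian manifold with periodic coefficients}, Ann. of Math. 33 (1932).
\bibitem{Jin} G. Jin, \emph{Adding viscosity can destroy stochastic homogenization of quasiconvex Hamilton--Jacobi equations}, arXiv:2612.01450.
\bibitem{KRV} E. Kosygina, F. Rezakhanlou and S. R. S. Varadhan, \emph{Stochastic homogenization of Hamilton--Jacobi--Bellman equations}, Comm. Pure Appl. Math. 59 (2006).
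\bibitem{Lieberman} G. M. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.
\bibitem{LS} P.-L. Lions and P. E. Souganidis, \emph{Homogenization of degenerate second-order PDE in periodic and almost periodic environments and applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005).
\bibitem{LS2} P.-L. Lions and P. E. Souganidis, \emph{Homogenization of ``viscous'' Hamilton--Jacobi equations in stationary ergodic media}, Comm. Partial Differential Equations 30 (2005).
\bibitem{RT} F. Rezakhanlou and J. E. Tarver, \emph{Homogenization for stochastic Hamilton--Jacobi equations}, Arch. Ration. Mech. Anal. 151 (2000).
\bibitem{Souganidis} P. E. Souganidis, \emph{Stochastic homogenization of Hamilton--Jacobi equations and some applications}, Asymptot. Anal. 20 (1999).
\bibitem{Ziliotto} B. Ziliotto, \emph{Stochastic homogenization of nonconvex Hamilton--Jacobi equations: a counterexample}, Comm. Pure Appl. Math. 70 (2017).
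\end{thebibliography}
\end{document}
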